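# A necessary and sufficient condition for mixing of nonuniformly hyperbolic maps with infinite measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Melbourne proved mixing for infinite measure nonuniformly hyperbolic diffeomorphisms whose first return time $\varphi$ to a set $Y$ has regularly varying tails of index $\beta\in(0,1]$, under a smooth tails condition when $\beta\le\frac12$. We remove all assumptions on the tails: mixing holds if and only if $\mu(\varphi=n)=o(\mu(Y\cap f^{-n}Y))$, and it then holds to all orders. For regularly varying tails we express this criterion, and the normalising sequence, in terms of the law of $\varphi$. We also show that the classical normalisation is valid exactly under the Caravenna–Doney condition. The results apply to noninvertible systems as well.

## 1. Introduction

### 1.1 Setting

Let $f$ be a conservative measure-preserving transformation of a $\sigma$-finite space $(M,\mu)$, and let $\mu(Y)=1$. Let $\varphi$ be the first return time to $Y$ and $F=f^\varphi$. We assume throughout:

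**(G)** There is a measure-preserving semiconjugacy from $F$ onto an ergodic probability-preserving Gibbs–Markov map $(\bar F,\bar Y,\bar\mu)$. The function $\varphi$ is constant on the elements of the pullback $\alpha$ of the Markov partition. Either the semiconjugacy is the identity (the *one-sided case*), or $f$ is invertible mod $\mu$ (the *invertible case*).

**(Ap)** The sums of $\varphi$ along the periodic orbits of the Markov shift of $\bar F$ have greatest common divisor $1$.

As in [M], Gibbs–Markov means big images and a uniformly piecewise Lipschitz potential. Full branches are not required. Hypotheses (P1)–(P4) of [M] imply (G). Condition (Ap) is implicit there. It is necessary, because for $a\in\alpha$ we have $\mu(a\cap f^{-n}a)=0$ unless the greatest common divisor divides $n$.

Let $\alpha_k=\bigvee_{j=0}^{k-1}F^{-j}\alpha$ in the one-sided case and $\alpha_k=\bigvee_{j=-k}^{k-1}F^{-j}\alpha$ in the invertible case. A *step function* is a bounded function that is constant on the elements of some $\alpha_k$. Let $\mathcal R$ be the space of measurable $v:Y\to\mathbb R$ such that, for every $\varepsilon>0$, there are step functions $v^-\le v\le v^+$ with $\int(v^+-v^-)\,d\mu<\varepsilon$. These functions are extended by zero outside $Y$.

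In the setting of [M], the diameters of the elements of $\alpha_k$ tend to zero uniformly, by (P2) and the product structure. So $\mathcal R$ contains every bounded, almost everywhere continuous function on $Y$, and in particular every Hölder function.

We call $f$ *mixing* if there are constants $c_n$ such that
$$c_n\int v\cdot w\circ f^n\,d\mu\longrightarrow\int v\,d\mu\int w\,d\mu\qquad\text{for all }v,w\in\mathcal R.\tag{1.1}$$
Put
$$p_n=\mu(\varphi=n),\qquad u_n=\mu(Y\cap f^{-n}Y),\qquad A(x)=1/\mu(\varphi>x).$$
Taking $v=w=1_Y$ in (1.1) shows that $c_n\sim1/u_n$.

### 1.2 Previous results

Suppose that $\mu(\varphi>n)=\ell(n)n^{-\beta}$ with $\ell$ slowly varying. Let $a_n=\frac{\pi}{\sin\pi\beta}\ell(n)n^{1-\beta}$ for $\beta\in(0,1)$, and $a_n=\sum_{j<n}\ell(j)/j$ for $\beta=1$. Melbourne [M, Theorem 2.2] proved (1.1) with $c_n=a_n$ for Hölder observables in two cases:

- $\beta\in(\frac12,1]$;
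- $\beta\in(0,\frac12]$ and $p_n=O(\ell(n)n^{-1-\beta})$.

The one-sided versions are due to Melbourne and Terhesiu [MT] and Gouëzel [G], following Thaler [T]. Liverani and Terhesiu [LT] and Bruin and Terhesiu [BT] treat other invertible systems, again with regularly varying tails and with extra assumptions when $\beta\le\frac12$. Aaronson [Aa] recently proved mixing without regular variation for exact parabolic inner functions, by complex-analytic methods.

More is known when the return times are independent.

- Mixing is equivalent to $u_{n+1}/u_n\to1$ (Orey [O], Krickeberg [K]).
- This ratio property was studied by de Bruijn and Erdős [BE] and by Garsia, Orey and Rodemich [GOR]. It holds, for example, if $\limsup p_{n+1}/p_n\le1$.
- Completing work of Garsia and Lamperti [GL] and Doney [D], Caravenna and Doney [CD, Theorem 1.4] proved for $\beta\le\frac12$ that $a_nu_n\to1$ if and only if
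$$\lim_{\delta\to0}\limsup_{n\to\infty}\frac n{A(n)}\sum_{1\le j\le\delta n}p_{n-j}\frac{A(j)^2}{j}=0.\tag{CD}$$
- Nagaev [N] treats the case where $np_n$ is slowly varying. Kevei and Terhesiu [KT] treat semistable laws of index greater than $\frac12$.

### 1.3 New results

Let $\mathcal B$ be the space of Lipschitz functions on $\bar Y$ for the symbolic metric, and let $R$ be the transfer operator of $\bar F$. The renewal operators of [MT] are
$$T_nv=\sum_{k\ge0}R^k(1_{\{\varphi_k=n\}}v),\qquad\text{where }\varphi_k=\sum_{j<k}\varphi\circ\bar F^j.$$

**Theorem A.** *Assume only (G) and (Ap). The following are equivalent.*

(a) *$f$ is mixing.*

(b) *$p_n=o(u_n)$.*

(b′) *$p_n=o(u_{n+h})$ for some integer $h\ge0$.*

(c) *$u_{n+1}/u_n\to1$.*

(d) *$u_n^{-1}T_nv\to\int v\,d\bar\mu$ uniformly on $\bar Y$, for every $v\in\mathcal B$.*

(e) *For all $r\ge1$ and $v_0,\dots,v_r\in\mathcal R$, as $\min_i n_i\to\infty$,*
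$$\frac1{u_{n_1}\cdots u_{n_r}}\int\prod_{i=0}^r v_i\circ f^{n_1+\dots+n_i}\,d\mu\longrightarrow\prod_{i=0}^r\int v_i\,d\mu.$$

So $f$ is mixing exactly when a return at time $n$ is unlikely to be the first return. This can be checked without knowing the asymptotics of $u_n$.

**Theorem B.** *Each of the following conditions implies that $f$ is mixing.*

(i) *$p_n\asymp\pi_n$ for a positive sequence with $\limsup\pi_{n+1}/\pi_n\le1$, for instance a decreasing sequence.*

(ii) *$\mu(\varphi>n)\asymp\ell(n)n^{-\beta}$, with $\beta\in(0,1)$ and $\ell$ slowly varying, and $p_n=o(n^{\beta-1}/\ell(n))$. The last condition is automatic if $\beta>\frac12$.*

For regularly varying tails we obtain a complete answer in terms of the law of $\varphi$. For a sequence $(x_n)_{n\ge0}$, put
$$(\mathcal Kx)_0=0,\qquad(\mathcal Kx)_n=\frac1n\sum_{k=1}^nkp_kx_{n-k}.$$

**Theorem C.** *Suppose that $\mu(\varphi>n)=\ell(n)n^{-\beta}$ with $\beta\in(0,1)$. Let $d=\lfloor1/\beta\rfloor$ and*
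$$b^{(r)}_0=0,\qquad b^{(r)}_n=\frac{A(n)^r}{n\,\Gamma(1-\beta)^r\,\Gamma(r\beta)},\qquad\omega=(d-1)!\,\mathcal K^{d-1}b^{(d)}.$$

(i) *$f$ is mixing if and only if $p_n=o(\omega_n)$. In that case $u_n\sim\omega_n$.*

(ii) *The following are equivalent: (1.1) holds with $c_n=a_n$; $a_nu_n\to1$; condition (CD) holds.*

Note that $b_n^{(1)}=1/a_n$. For $\beta=1$, [MT, Theorem 2.1] gives $a_nu_n\to1$, so Theorem A applies. At the other endpoint $\beta=0$, we extend Nagaev's theorem to dynamical systems.

**Theorem D.** *If $np_n$ is slowly varying, then $f$ is mixing and $u_n\sim p_n/\mu(\varphi>n)^2$.*

Theorem C(ii) replaces the hypotheses of Melbourne's theorem by the optimal one. Theorems A, B and C(i) go further: they give mixing without regular variation, and in cases where (CD) fails. Section 8 gives examples.

To my knowledge these results are new in both the invertible and the one-sided case. I have not found the implication (b)⇒(c) or Theorem C(i) in the literature even for independent return times. Error rates and the non-Markov maps of [LT] are not considered here.

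**Notation.** Sequences vanish at negative indices, $*$ denotes convolution, $u^{(r)}=u^{*r}$, and $\kappa_n=np_n$. The relations $\ll$, $\gg$ and $\asymp$ mean inequalities up to constants, for large $n$.

## 2. Words and connectors

We identify $\bar Y$ with its Markov shift. The metric is $\theta^{s(x,y)}$, where $s(x,y)$ is the length of the longest common prefix. The norm of $\mathcal B$ is $\|v\|=|v|_\infty+\operatorname{Lip}v$.

Elements of $\alpha$ are called *letters*. A *word* is an admissible finite string $a=a_0\cdots a_{k-1}$, possibly empty. It has length $|a|=k$, cylinder $[a]$, measure $m(a)=\mu[a]$, and *duration* $\varphi(a)=\sum_i\varphi(a_i)$. Let $W_n$ be the set of words of duration $n$. Write
$$R_av(x)=R^{|a|}(1_{[a]}v)(x)=g_a(x)v(ax),$$
with $g_a(x)=0$ if $ax$ is not admissible. Then $u_n=\sum_{a\in W_n}m(a)$ and $T_n=\sum_{a\in W_n}R_a$. For $n\ge1$,
$$T_n=\sum_{y\in\alpha}R_yT_{n-\varphi(y)}=\sum_{y\in\alpha}T_{n-\varphi(y)}R_y.\tag{2.1}$$

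We use two standard facts about Gibbs–Markov maps; see [AD] and [MT, §§2, 11].

*Distortion.* There is $D>1$ such that
$$\|R_a\|\le Dm(a),\qquad D^{-1}m(a)\le g_a(x)\le Dm(a)\quad\text{if $ax$ is admissible}.\tag{2.2}$$
Hence $\|T_n\|\le Du_n$. Also $D^{-1}\le m(ab)/(m(a)m(b))\le D$ whenever $ab$ is admissible.

*Spectrum.* The operator $R$ is power bounded and quasi-compact on $\mathcal B$, and $1$ is a simple eigenvalue. Hence $k^{-1}\sum_{j<k}R^j\to P$ in operator norm, where $Pv=\int v\,d\bar\mu$. Put $R(z)v=R(z^\varphi v)$. Under (Ap), $I-R(z)$ is invertible for $|z|\le1$, $z\ne1$.

The next lemma is a version of the "big images and preimages" property (cf. [S]) that keeps track of duration.

**Lemma 2.1.** *There is $J\ge1$ such that, for every $t\ge J$, there is a finite set $\mathcal C_t\subset W_t$ with the following property: for all letters $y,z$, some $c\in\mathcal C_t$ makes $ycz$ admissible.*

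*Proof.* Since $\int g_y\,d\bar\mu=m(y)$, (2.2) shows that the successors of any letter have total measure at least $1/D$. Since $\sum_yg_y=R1=1$, the same holds for predecessors. So a finite set $S$ of letters of measure greater than $1-1/D$ contains a successor and a predecessor of every letter.

The shift is irreducible by ergodicity. By (Ap), for $s,s'\in S$ and all large $t$, there is a word of duration $t$ beginning with $s$ and ending with $s'$. Choose one such word for each pair. ∎

For words $a,b$, let $a\diamond b=acb$, where $c\in\mathcal C_J$ is a fixed choice making this word admissible. We call $c$ a *connector*, and we insert it even if $a$ or $b$ is empty. Products are formed from left to right. By (2.2),
$$m(a^1\diamond\cdots\diamond a^r)\ge C_r^{-1}m(a^1)\cdots m(a^r).\tag{2.3}$$
Every connector has duration exactly $J$. So, within a given word, either endpoint of a connector determines the other.

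**Lemma 2.2.** *For $n\ge0$, $t\ge J$ and $r\ge1$,*
$$u_{n+t}\ge\inf T_{n+t}1\ge C_t^{-1}u_n,\tag{2.4}$$
$$(p^{*r}*u)_n\le C_ru_{n+rJ},\tag{2.5}$$
$$(\kappa*u^{(r+1)})_n\le C_r(n+2J)\,u^{(r)}_{n+2J}.\tag{2.6}$$
*In particular, $u_n>0$ for $n\ge J$.*

*Proof.* Given $x$ and $a\in W_n$, choose $c\in\mathcal C_t$ with $acx$ admissible. The words $ac$ are distinct and $g_{ac}(x)\ge C_t^{-1}m(a)$. This gives (2.4).

For letters $y_i$ and words $w$, the map $(y_1,\dots,y_r,w)\mapsto y_1\diamond\cdots\diamond y_r\diamond w$ is injective. With (2.3) this gives (2.5).

Summing over words with one marked letter $y$, we have
$$nu_n=\sum_{(a,y,b):\ ayb\in W_n}\varphi(y)\,m(ayb).\tag{2.7}$$
The map sending an arbitrary triple $(a,y,b)$ to $a\diamond y\diamond b$, with $y$ marked, is injective. This gives (2.6) for $r=1$. For general $r$, convolve with $u^{(r-1)}$ and use the identity
$$nu^{(r)}_n=r\sum_jju_ju^{(r-1)}_{n-j}.\tag{2.8}$$
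∎

## 3. The main estimate

**Proposition 3.1.** *If (b′) holds, then $u_{n+1}\asymp u_n$ and*
$$\lim_{K\to\infty}\limsup_{n\to\infty}\frac1{u_n}\sum_{k>K}p_ku_{n-k}=0.\tag{3.1}$$

By (b′), replacing a long letter by an arbitrary word of about the same duration gains a large factor in measure. The difficulty is that this replacement is many-to-one. We overcome it by using two longer letters to mark where the replacement took place.

*Proof.* Put $\lambda=2D$ and $\hat u_n=\sup_{j\ge0}\lambda^{-j}u_{n+j}$. Then $u_{n+j}\le\hat u_{n+j}\le\lambda^j\hat u_n$ for $j\ge0$.

For $K\ge\max(J,h)$, call a letter *large* if its duration exceeds $K$, and put
$$q_k=p_k1_{\{k>K\}},\qquad\varepsilon_K=\sup_{k>K}p_k/u_{k+h}.$$
By hypothesis, $\varepsilon_K\to0$. In Steps 1–3, the constants $C$ do not depend on $n$, $K$ or $N$.

**Step 1: $(q^{*3}*u)_n\le C\varepsilon_K\hat u_n$.** By symmetry,
$$(q^{*3}*u)_n\le6\sum_{K<i\le j\le k}p_ip_jp_ku_{n-i-j-k}\le6\varepsilon_K\sum_{K<i\le j\le k}p_j\,u_{i+h}\,p_k\,u_{n-i-j-k}.$$
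The last sum is the sum of $m(y)m(b)m(z)m(w)$ over quadruples in which $y,z$ are letters of durations $j,k$, and $b\in W_{i+h}$, $w\in W_{n-i-j-k}$. Send such a quadruple to
$$y\diamond b\diamond z\diamond w\in W_{n+h+3J}.$$

This map is at most two-to-one. Indeed, the first letter of the image is $y$, which determines $j$. The connectors contain no letter of duration at least $j$. The word $b$ contains at most one, since $\varphi(b)\le j+h<2j$. So $z$ is the first or second letter after $y$ of duration at least $j$. The position of $z$ determines $b$ and $w$.

By (2.3), the last sum is therefore at most $Cu_{n+h+3J}\le C\hat u_n$.

**Step 2: $p^{*r}_n=o(\hat u_n)$ for each $r\ge1$.** One of the $r$ indices in the convolution is at least $n/r$. By (b′) and (2.5),
$$p_n^{*r}\le r\sum_{k\ge n/r}p_k\,p^{*(r-1)}_{n-k}\le o(1)\,(u*p^{*(r-1)})_{n+h}=o(\hat u_n).$$

**Step 3: (3.1) holds with $\hat u_n$ in the denominator.** The quantity $(q*u)_n$ is the sum of $m(y)m(w)$ over large letters $y$ and words $w$ with $\varphi(y)+\varphi(w)=n$. Fix $N\ge1$. The pairs with $|w|<N$ contribute at most $\sum_{r=1}^ND^rp_n^{*r}=o(\hat u_n)$.

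If $|w|\ge N$ and $1\le i\le N$, write $w=w'w''$ with $|w'|=i$. Form the word $w'\diamond y\diamond w''\in W_{n+2J}$ and mark the inserted letter $y$. The marked word determines $(y,w,i)$ and has measure at least $C^{-1}m(y)m(w)$. The mark lies among its first $N'=N+J+1$ letters.

Let $B(a)$ be the number of large letters among the first $N'$ letters of $a$. We obtain
$$(q*u)_n\le o(\hat u_n)+\frac CN\sum_{a\in W_{n+2J}}B(a)\,m(a).\tag{3.2}$$

Words with $B(a)\le2$ contribute at most $2u_{n+2J}\le C\hat u_n$ to this sum. If $B(a)\ge3$, write $a=a^0y_1a^1y_2a^2y_3a^3$, where $y_1,y_2,y_3$ are the first three large letters. Send $a$ to
$$(y_1,\ y_2,\ y_3,\ a^0\diamond a^1\diamond a^2\diamond a^3).$$
The image and the lengths of $a^0,a^1,a^2$ determine $a$, so this map is at most $N'^3$-to-one. By (2.2), (2.3) and Step 1, these words have total measure at most
$$CN'^3(q^{*3}*u)_{n+5J}\le CN'^3\varepsilon_K\hat u_n.$$
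Since $B\le N'$, (3.2) gives
$$\limsup_{n\to\infty}\frac{(q*u)_n}{\hat u_n}\le\frac CN+CN'^4\varepsilon_K.$$
Let $K\to\infty$ and then $N\to\infty$.

**Step 4: $\hat u_n\ll u_n$.** By Step 3, we can fix $K$ and $n_0>K$ such that $D(q*u)_n\le\frac12\hat u_n$ for $n\ge n_0$.

Call $n$ *good* if $\hat u_n=u_n$. Since $u_i\le1$, the sequence $\lambda^{-i}u_i$ attains its maximum on each half-line $i\ge n$, and every maximiser is good. So there are arbitrarily large good integers.

Let $n\ge n_0$ be good. The inequality $u_n\le D(p*u)_n$ gives
$$u_n\le2D\max_{1\le k\le K}u_{n-k}.$$
Hence $\lambda^{-n}u_n\le\lambda^{-(n-k)}u_{n-k}$ for some $1\le k\le K$. The maximum of $\lambda^{-i}u_i$ over $i\ge n-K$ is therefore attained in $[n-K,n-1]$, so this interval contains a good integer. Descending from arbitrarily large good integers, we see that any $K$ consecutive integers beyond $n_0$ include a good one.

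For large $n$, choose a good $n'$ with $J\le n-n'<J+K$. By (2.4),
$$\hat u_n\le\lambda^{J+K}u_{n'}\ll u_n.$$
Together with Step 3 this proves (3.1). It also gives $u_{n+1}\le\lambda\hat u_n\ll u_n$ and $u_n\ll u_{n+J}\ll\hat u_{n+1}\ll u_{n+1}$. ∎

## 4. A minimum principle

The following lemma adapts the classical argument of Erdős, Feller and Pollard [EFP]. In this section, error terms in relations between functions are uniform on $\bar Y$.

**Lemma 4.1.** *Suppose that $u_{n+1}\asymp u_n$. Let $\psi_n\in\mathcal B$ be real functions with $\|\psi_n\|\ll u_n$ and $\liminf_n\inf\psi_n/u_n=0$. Suppose that for every letter $y$,*
$$\psi_n\ge R_y\psi_{n-\varphi(y)}-o(u_n).\tag{4.1}$$
*Then $\liminf_nu_n^{-1}\sum_{j=0}^K|\psi_{n-j}|_1=0$ for every $K\ge0$.*

*Proof.* We have $\psi_n\ge-o(u_n)$. By iteration, (4.1) holds with $y$ replaced by any fixed word. Choose $n_i\to\infty$ and points $x_i$ with $\psi_{n_i}(x_i)=o(u_{n_i})$.

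Given $\eta>0$, choose $r\ge1$ with $\theta^r<\eta$, and a finite set $S$ of words of length $r$ with total measure greater than $1-\eta$. Put $t=J+\max_{b\in S}\varphi(b)$.

For $b\in S$, $0\le j\le K$ and each $i$, choose $c\in\mathcal C_{t+j-\varphi(b)}$ with $bcx_i$ admissible. Only finitely many words $bc$ occur. So (4.1) and (2.2) give
$$\psi_{n_i-t-j}(bcx_i)=o(u_{n_i}).$$
Put $n=n_i-t$. The Lipschitz bound gives $|\psi_{n-j}|\le(C_K\eta+o(1))u_n$ on $\bigcup_{b\in S}[b]$. Elsewhere $|\psi_{n-j}|\le C_Ku_n$. Hence $|\psi_{n-j}|_1\le(2C_K\eta+o(1))u_n$, where $C_K$ does not depend on $\eta$. ∎

**Proposition 4.2.** *(c) implies (b).*

*Proof.* Put $\phi_n=T_n1$, $l=\liminf_n\inf\phi_n/u_n$ and $\psi_n=\phi_n-lu_n$. Let $S$ be a finite set of letters containing a given letter $y$. By (2.1), (c) and $\sum_{a\in\alpha}g_a=1$,
$$\phi_n\ge\sum_{a\in S}\big(R_a\psi_{n-\varphi(a)}+lu_{n-\varphi(a)}g_a\big)\ge R_y\psi_{n-\varphi(y)}+lu_n\Big(1-D\sum_{a\notin S}m(a)\Big)-o(u_n).$$
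Since $S$ is arbitrary, (4.1) holds. As $\int\psi_n\,d\bar\mu=(1-l)u_n$, Lemma 4.1 gives $l=1$.

Integrating (2.1), we get for every fixed $K$
$$u_n=\sum_{k=1}^n\int_{\{\varphi=k\}}\phi_{n-k}\,d\bar\mu\ge p_n+(1-o(1))\,\mu(\varphi\le K)\,u_n.$$
Letting $K\to\infty$ proves (b). ∎

**Proposition 4.3.** *(b′) implies (c) and (d).*

*Proof.* By Proposition 3.1, $u_{n+1}\asymp u_n$. Moreover, for every $\eta>0$, every sufficiently large finite set $S$ of letters satisfies
$$\sum_{y\notin S}m(y)\le\eta,\qquad\sum_{y\notin S}m(y)u_{n-\varphi(y)}\le\eta u_n\quad\text{for all large }n.\tag{4.2}$$
To see this, use (3.1) for letters of duration greater than some $K$, and $u_{n-k}\le C_Ku_n$ for the others.

Let $v\in\mathcal B$ with $\inf v>0$, and put $\phi_n=T_nv$. By (2.2) and (2.4), $\phi_n\asymp u_n$ uniformly. Consider either of the choices
$$L=\limsup_n\sup\frac{\phi_{n-1}}{\phi_n},\qquad\psi_n=L\phi_n-\phi_{n-1},$$
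$$L=\liminf_n\inf\frac{\phi_{n-1}}{\phi_n},\qquad\psi_n=\phi_{n-1}-L\phi_n.$$
In both cases $0<L<\infty$ and $\liminf_n\inf\psi_n/u_n=0$. By (2.1) and (4.2),
$$\psi_n=\sum_{y\in S}R_y\psi_{n-\varphi(y)}+O(\eta u_n).$$
Each summand is at least $-o(u_n)$, and $\eta$ is arbitrary. So (4.1) holds.

Fix $\eta$ and $S$, and let $K=\max_{y\in S}\varphi(y)$. By Lemma 4.1, along some sequence $n\to\infty$ we have $|\phi_{n-k}-L^k\phi_n|_1=o(u_n)$ for all $k\le K$. Integrating (2.1) and using (4.2) gives, along this sequence,
$$\sum_{y\in S}(L^{\varphi(y)}-1)\int_{[y]}\phi_n\,d\bar\mu=O(\eta u_n)+o(u_n).$$
The terms on the left all have the same sign, and $|L^{\varphi(y)}-1|\ge|L-1|$. Hence $|L-1|(1-\eta)=O(\eta)$, and so $L=1$.

Thus $\phi_{n-1}/\phi_n\to1$ uniformly. By linearity,
$$T_nv-T_{n-1}v=o(u_n)\qquad\text{for every }v\in\mathcal B.\tag{4.3}$$
Taking $v=1$ and integrating proves (c).

Insert (4.2) and (4.3) into the two equations (2.1). This gives $T_nv=RT_nv+o(u_n)$ and $T_nv=T_nRv+o(u_n)$. By iteration, both relations hold with $R$ replaced by $k^{-1}\sum_{j<k}R^j$ for any fixed $k$. These averages converge to $P$ in norm and $\|T_n\|\le Du_n$, so both relations hold with $R$ replaced by $P$. The first then gives $T_n1=u_n+o(u_n)$, and the second gives (d). ∎

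## 5. Proof of Theorems A and B(i)

The implication (b)⇒(b′) is trivial. In view of Propositions 4.2 and 4.3, and since (e)⇒(a), two steps remain for Theorem A.

**Each of (a) and (d) implies (b).** Let $E$ be a finite union of elements of $\alpha$. Either hypothesis gives $\mu(E\cap f^{-n}Y)/u_n\to\mu(E)$. For large $n$, the set $\{\varphi=n\}$ lies in $(Y\setminus E)\cap f^{-n}Y$. Hence $\limsup p_n/u_n\le1-\mu(E)$, which can be made arbitrarily small.

**(c) and (d) together imply (e).** Put $t_i=n_1+\dots+n_i$ and $t_0=0$. For cylinders $E_i=[a^i]$ we have
$$\mu\Big(\bigcap_{i=0}^rf^{-t_i}E_i\Big)=\int1_{E_r}T_{n_r}\big(1_{E_{r-1}}\cdots T_{n_1}1_{E_0}\big)\,d\bar\mu.$$
By (d), the bound $|T_nv|_\infty\le Du_n|v|_\infty$, and induction on $r$,
$$\mu\Big(\bigcap_{i=0}^rf^{-t_i}E_i\Big)\sim u_{n_1}\cdots u_{n_r}\prod_{i=0}^r\mu(E_i).\tag{5.1}$$

In the invertible case, an element of $\alpha_k$ has the form $F^k[a]=f^s[a]$, where $|a|=2k$ and $s=\varphi(a_0\cdots a_{k-1})$. Replacing each $E_i$ by $f^{s_i}E_i$ changes the gaps $n_i$ by fixed amounts. So, by (c), (5.1) holds for elements of $\alpha_k$ in both cases. It also holds when all $E_i=Y$.

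Let $\nu_{\mathbf n}$ be the law of $(f^{t_0}x,\dots,f^{t_r}x)$ under $\mu$ conditioned on $\bigcap_if^{-t_i}Y$. This is a probability measure on $Y^{r+1}$. By (5.1), it converges to $(\mu|_Y)^{r+1}$ on each element of the countable partition $\alpha_k^{r+1}$. By Scheffé's lemma, the integrals of products of step functions converge. Approximation from above and below gives (e) for nonnegative $v_i\in\mathcal R$, and multilinearity gives the general case. Theorem A is proved. ∎

**Proof of Theorem B(i).** By (2.5), for every fixed $I$,
$$\liminf_n\frac{u_{n+J}}{p_n}\ge C^{-1}\liminf_n\sum_{j\le I}\frac{p_{n-j}}{p_n}u_j\ge c\sum_{j\le I}u_j,$$
where $c>0$ does not depend on $I$. Now $\sum_ju_j=\sum_k\sum_{|a|=k}m(a)=\infty$, so (b′) holds. ∎

## 6. An equation for the normalising sequence

For independent return times, differentiating the generating function of $u$ gives the classical identity $nu_n=(\kappa*u*u)_n$. For mixing systems this identity holds asymptotically.

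**Proposition 6.1.** *Suppose that $f$ is mixing. If $r\ge1$ and $x_n\sim u^{(r+1)}_n$, then $u_n^{(r)}\sim r(\mathcal Kx)_n$. In particular, $nu_n\sim(\kappa*u^{(2)})_n$.*

*Proof.* The probability measures $v\mapsto u_j^{-1}\int T_jv\,d\bar\mu$ converge to $\bar\mu$ on every cylinder. A function with $\|v\|\le1$ oscillates by at most $\theta^k$ on cylinders of length $k$. So Scheffé's lemma gives
$$\sup_{\|v\|\le1}\Big|u_j^{-1}\int T_jv\,d\bar\mu-\int v\,d\bar\mu\Big|\longrightarrow0.$$
Apply this to $v=R_yT_i1$, which has norm at most $D^2m(y)u_i$, and use (d). As $i,j\to\infty$, uniformly in the letter $y$,
$$\int T_jR_yT_i1\,d\bar\mu=(1+o(1))\,u_i\,m(y)\,u_j.\tag{6.1}$$

By (2.7),
$$nu_n=\sum_{i+\varphi(y)+j=n}\varphi(y)\int T_jR_yT_i1\,d\bar\mu.$$
Replacing each integral by $u_im(y)u_j$ gives $(\kappa*u^{(2)})_n$. In either sum, the terms with $\min(i,j)\le I$ contribute at most $2D^2\sum_{i\le I}(\kappa*u)_{n-i}$. For fixed $I$ this is $o(nu_n)$, by Proposition 3.1 and the bound
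$$(\kappa*u)_n\le C_Ku_n+n\sum_{k>K}p_ku_{n-k}.$$
With (6.1), this proves $nu_n\sim(\kappa*u^{(2)})_n$.

For $r\ge2$, substitute this relation into (2.8). Increasing a largest index in the convolution by one shows that $u^{(r)}_{n-1}\ll u_n^{(r)}$. So, for fixed $j$, we have $u^{(r-1)}_{n-j}\le u^{(r)}_{n-j}=o(nu_n^{(r)})$, and bounded values of $j$ in (2.8) are negligible. Hence $u_n^{(r)}\sim r(\mathcal Ku^{(r+1)})_n$.

Finally, changing $x_0,\dots,x_I$ changes $(\mathcal Kx)_n$ by $O(\sum_{j\le I}p_{n-j})=o(u_n)$, and $u_n\le u_n^{(r)}$. So $u^{(r+1)}$ may be replaced by any asymptotically equivalent sequence. ∎

**Proof of Theorem D.** Mixing follows from Theorem B(i). By Karamata's theorem [BGT, §1.5], $A$ is slowly varying and $\kappa_nA(n)\to0$.

Decomposing according to the last visit to $Y$ up to time $n$ gives
$$1=\sum_{j=0}^n\int_{\{\varphi>n-j\}}T_j1\,d\bar\mu.$$
By (d), it follows that $\sum_{j=0}^nu_j/A(n-j)\to1$. Karamata's Tauberian theorem [BGT, §1.7] then gives $\sum_{j\le n}u^{(r)}_j\sim A(n)^r$ for $r=1,2$.

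Now use $nu_n\sim\sum_{i+k+j=n}\kappa_ku_iu_j$. The terms with $k\ge n/2$ contribute $(1+o(1))\kappa_nA(n)^2$. The other terms have $\max(i,j)\in[n/4,n)$, and they contribute at most
$$2\max_{n/4\le i<n}u_i\ \sum_{j\le n}u_j\sum_{k\le n}\kappa_k=o(n)\max_{n/4\le i<n}u_i.$$
Since $p_nA(n)^2$ is regularly varying, the ratio $x_n=u_n/(p_nA(n)^2)$ satisfies
$$x_n=1+o(1)+o(1)\max_{n/4\le i<n}x_i.$$
By induction $x_n$ is bounded, and hence $x_n\to1$. ∎

## 7. Proof of Theorems B(ii) and C

In this section $\mu(\varphi>n)\asymp\ell(n)n^{-\beta}$ with $\beta\in(0,1)$. Potter's bounds [BGT, Theorem 1.5.6] then hold for $A$ up to constants. They imply that, for some $\varepsilon>0$ and all large $x$,
$$\int_Y\min(\varphi/x,1)\,d\mu\ll\frac1{A(x)},\qquad\mu(\varepsilon x<\varphi\le x)\ge\frac1{A(x)}.\tag{7.1}$$

**Lemma 7.1.**

(i) *For every $r\ge1$, $u_n^{(r)}\gg A(n)^r/n$.*

(ii) *If $A$ is regularly varying and $r\beta>1$, then $u^{(r)}_n\sim b^{(r)}_n$.*

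*Proof.* We begin with the usual perturbation argument [AD, MT]. Let
$$U(z)=\sum_nu_nz^n=\int(I-R(z))^{-1}1\,d\bar\mu.$$
This function is bounded on the unit disc outside any neighbourhood of $1$.

Let $z=e^{-s}$ with $\operatorname{Re}s>0$ and $|s|$ small, and put $\delta=1/A(1/|s|)$. By (2.2) and (7.1), $\|R(z)-R\|\ll\delta$. So $R(z)$ has a simple eigenvalue $\rho(z)$ near $1$, with an eigenfunction $v_z=1+O(\delta)$ of integral $1$. Moreover,
$$\rho(z)=\int z^\varphi\,d\bar\mu+\int(R(z)-R)(v_z-1)\,d\bar\mu=\int z^\varphi\,d\bar\mu+O(\delta^2),$$
$$U(z)=\frac{1+O(\delta)}{1-\rho(z)}+O(1).$$

On the half-plane $\operatorname{Re}w\ge0$, the function $\operatorname{Re}(1-e^{-w})$ is nonnegative, and it is bounded away from zero for $\varepsilon\le|w|\le1$. Thus (7.1) gives $|1-\rho(z)|\asymp\delta$. By Potter's bounds, for any $\beta'\in(0,\beta)$,
$$U(e^{-1/x})\asymp A(x),\qquad|U(e^{-(1+it)/N})|\ll A(N)(1+|t|)^{-\beta'}\quad(|t|\le\pi N).\tag{7.2}$$
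For all $j\in\mathbb Z$, Cauchy's formula reads
$$u_j^{(r)}=\frac1{2\pi N}\int_{-\pi N}^{\pi N}U(e^{-(1+it)/N})^r\,e^{(1+it)j/N}\,dt.\tag{7.3}$$

*Proof of (ii).* For $\operatorname{Re}\zeta>0$, dominated convergence gives
$$A(N)\int(1-e^{-\zeta\varphi/N})\,d\bar\mu=\zeta\int_0^\infty e^{-\zeta x}\frac{A(N)}{A(Nx)}\,dx\longrightarrow\Gamma(1-\beta)\zeta^\beta.$$
Hence $U(e^{-\zeta/N})/A(N)\to\zeta^{-\beta}/\Gamma(1-\beta)$. Take $j=N$ in (7.3), and apply dominated convergence using (7.2) with $r\beta'>1$. The result follows from Laplace's formula
$$\frac1{2\pi}\int_{\mathbb R}(1+it)^{-r\beta}e^{1+it}\,dt=\frac1{\Gamma(r\beta)}.$$

*Proof of (i).* For a large constant $L$, (7.2) gives
$$\sum_{j\le LN}u_j\ge U(e^{-2/N})-e^{-L}U(e^{-1/N})\gg A(N).$$
It follows that, for every $r\ge0$,
$$\sum_{j\le N}u^{(r)}_j\gg A(N)^r.\tag{7.4}$$

Fix $r$ with $r\beta>2$. By (7.2) and (7.3),
$$|u_j^{(r)}-u_{j-1}^{(r)}|\ll A(N)^r/N^2\qquad\text{for all integers }j\le2N.$$
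Together with (7.4), this shows that there is $c\in(0,1)$ such that, for every large $N$, some integer $x\le N$ satisfies
$$u_j^{(r)}\ge cA(N)^r/N\qquad\text{whenever }|j-x|\le cN.\tag{7.5}$$
Since $u^{(r)}_{-1}=0$, we have $x\ge cN/2$.

Given a large $n$, take $N=\lfloor cn/8\rfloor$, the corresponding $x$, and $k=\lfloor n/x\rfloor$. Then $4/c\le k\le Q$ for an integer $Q$ independent of $n$.

If $j\in[n-N,n]$, then $|j/k-x|\le N/k\le cN/2$. Choose integers $j_1,\dots,j_{k-1}$ within $cN/(2k)$ of $j/k$, and put $j_k=j-\sum_{i<k}j_i$. There are $\gg N^{k-1}$ such choices, and all the $j_i$ lie in the range of (7.5). Therefore
$$u_j^{(kr)}\gg A(n)^{kr}/n\qquad\text{for }j\in[n-N,n].$$
For any fixed $s\ge Qr$, convolve with $u^{(s-kr)}$ and use (7.4). This gives $u_n^{(s)}\gg A(n)^s/n$.

Finally, if this bound holds for some $s\ge2$, then (2.6) and (7.1) give
$$u^{(s-1)}_{n+2J}\gg\frac1n\sum_{k\le n/2}kp_k\,u^{(s)}_{n-k}\gg\frac{A(n)^{s-1}}n.$$
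Downward induction proves (i). ∎

**Proof of Theorem B(ii).** Lemma 7.1(i) gives $u_n\gg n^{\beta-1}/\ell(n)$, so (b) holds. If $\beta>\frac12$, then $p_n\ll\ell(n)n^{-\beta}=o(n^{\beta-1}/\ell(n))$ automatically. ∎

From now on $A$ is regularly varying.

**Lemma 7.2.** *Let $r\ge1$. Then $r(\mathcal Kb^{(r+1)})_n\sim b_n^{(r)}$ if and only if*
$$\lim_{\delta\to0}\limsup_{n\to\infty}\frac n{A(n)^r}\sum_{1\le j\le\delta n}p_{n-j}\frac{A(j)^{r+1}}j=0.\tag{CD$_r$}$$
*Condition (CD) is $(\mathrm{CD}_1)$, and it implies every $(\mathrm{CD}_r)$. Condition $(\mathrm{CD}_r)$ always holds if $(r+1)\beta>1$.*

*Proof.* By Karamata's theorem,
$$\frac{A(n)}n\sum_{k\le tn}kp_k\longrightarrow\int_0^t\beta x^{-\beta}\,dx.$$
By the uniform convergence theorem for regularly varying functions, the terms with $k<(1-\delta)n$ in $r(\mathcal Kb^{(r+1)})_n/b_n^{(r)}$ therefore have sum converging to
$$\frac{r\beta\,\Gamma(r\beta)}{\Gamma(1-\beta)\,\Gamma((r+1)\beta)}\int_0^{1-\delta}x^{-\beta}(1-x)^{(r+1)\beta-1}\,dx.$$
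This tends to $1$ as $\delta\to0$. For $\delta\le\frac12$, the sum of the remaining terms is comparable to the expression in $(\mathrm{CD}_r)$, with constants independent of $\delta$. This proves the equivalence.

Since $A$ is nondecreasing, $(\mathrm{CD}_1)$ implies $(\mathrm{CD}_r)$. If $(r+1)\beta>1$, then $A(j)^{r+1}/j\ll A(n)^{r+1}/n$ for $j\le n$. The upper limit in $(\mathrm{CD}_r)$ is then $O((1-\delta)^{-\beta}-1)$, which tends to $0$. ∎

**Proof of Theorem C(i).** Suppose that $f$ is mixing. Since $(d+1)\beta>1$, Lemma 7.1(ii), Proposition 6.1 and Lemma 7.2 give
$$u^{(d)}\sim d\,\mathcal Kb^{(d+1)}\sim b^{(d)}.$$
Applying Proposition 6.1 a further $d-1$ times gives $u_n\sim\omega_n$. By (b), $p_n=o(\omega_n)$.

Conversely, suppose that $p_n=o(\omega_n)$. By Lemma 7.1(i) and (2.4), $b_n^{(d)}\le Cu^{(d)}_{n+J}$ for all $n\ge0$. If $0\le x_n\le Cu^{(r+1)}_{n+h}$ for all $n\ge0$, then (2.6) gives $(\mathcal Kx)_n\le C'u^{(r)}_{n+h+2J}$ for all $n\ge0$. By induction, $\omega_n\ll u_{n+(2d-1)J}$. So (b′) holds and $f$ is mixing. ∎

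**Proof of Theorem C(ii).** If (1.1) holds with $c_n=a_n$, then taking $v=w=1_Y$ gives $a_nu_n\to1$.

Suppose that $a_nu_n\to1$, that is, $u\sim b^{(1)}$. Then (c) holds, so $f$ is mixing with $c_n=a_n$. Convolving two regularly varying sequences of index $\beta-1$ gives
$$u_n^{(2)}\sim\frac{\Gamma(\beta)^2}{\Gamma(2\beta)}\,n\,(b_n^{(1)})^2=b_n^{(2)}.$$
By Proposition 6.1, $\mathcal Kb^{(2)}\sim u\sim b^{(1)}$. Lemma 7.2 now gives (CD).

Finally, suppose that (CD) holds. Its term $j=1$ shows that $p_n=o(A(n)/n)$, so $f$ is mixing by Theorem B(ii). Start from $u^{(d+1)}\sim b^{(d+1)}$. Proposition 6.1 and Lemma 7.2 give $u^{(r)}\sim r\mathcal Kb^{(r+1)}\sim b^{(r)}$ successively for $r=d,\dots,1$. Hence $a_nu_n\to1$. ∎

## 8. Examples

### 8.1 Arbitrary neutral fixed points

Let $\bar f(x)=2x-1$ on $[\frac12,1]$. Let its left branch be any increasing $C^2$ diffeomorphism $[0,\frac12]\to[0,1]$ with $\bar f'(0)=1$ and $\bar f'>1$ elsewhere. As in [M, Example 8.1], put
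$$f(x,y)=\begin{cases}(\bar fx,\ y/2),&x<\frac12,\\(\bar fx,\ (y+1)/2),&x\ge\frac12,\end{cases}\qquad Y=[\tfrac12,1]\times[0,1].$$

The quotient return map has full branches and derivative at least $2$. It is Gibbs–Markov by the usual $C^2$ distortion estimate, since the intervals visited during an excursion are disjoint. Its invariant density is positive and Lipschitz. The fixed point $1$ gives (Ap).

Let $x_0=1$, and let $x_{n+1}$ be the preimage of $x_n$ under the left branch. Then $p_n\sim c(x_{n-1}-x_n)$ for some $c>0$. These lengths decrease, because $\bar f'>1$. By Theorem B(i), **every such map is mixing of all orders**, with no assumption on the form of $\bar f(x)-x$ near $0$.

For instance, suppose that $\bar f(x)-x\sim x^2e^{-1/x}$. Then $e^{1/x_n}-e^{1/x_{n-1}}\to1$, so $p_n\sim c/(n\log^2n)$. Theorem D gives $u_n\sim1/(cn)$.

### 8.2 Three behaviours with the same tail exponent

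Fix $\beta\in(0,\frac12)$ and $N_i=2^i$ for $i\ge1$. Let $p_n=c(n^{-1-\beta}+e_n)$, where $c$ is a normalising constant and $e_n=0$ except as specified below. Any such law is realised by a tower over a baker's map with countably many strips. In all three cases $\mu(\varphi>n)\sim(c/\beta)n^{-\beta}$, and the smooth tails condition of [M] fails.

**1. Mixing with the classical normalisation.** Take $e_{N_i}=N_i^{\beta-1}/i$. The expression in (CD) is $O(\delta^{2\beta})+o(1)$. So (1.1) holds with $c_n=a_n$.

**2. No mixing with any normalisation.** Take $e_{N_i}=N_i^{\beta-1}$. For every $r\ge1$,
$$\sum_{1\le j\le n/2}p_{n-j}\,j^{(r+1)\beta-1}\ll n^{r\beta-1}+n^{\beta-1}n^{(r-1)\beta}\ll n^{r\beta-1}.$$
Thus $\mathcal Kb^{(r+1)}\ll b^{(r)}$ for every $r$, and so $\omega_n\ll n^{\beta-1}$. By Theorem C(i), $f$ is not mixing. In particular, the $o$ in Theorem B(ii) cannot be replaced by $O$.

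**3. Mixing with an anomalous normalisation.** Put $L_i=\lfloor N_i^{1-2\beta}\rfloor$, and take $e_n=N_i^{\beta-1}/i$ for $N_i\le n<N_i+L_i$. By Theorem B(ii), $f$ is mixing. At $n=N_i+L_i$, Proposition 6.1 and Lemma 7.1(i) give
$$a_nu_n\gg\frac1i\sum_{L_i/2\le j\le L_i}j^{2\beta-1}\gg\frac{L_i^{2\beta}}i\longrightarrow\infty.$$
So (CD) fails and (1.1) is false for $c_n=a_n$. Nevertheless $f$ is mixing of all orders, with normalisation $c_n=1/\omega_n$.

## References

[Aa] J. Aaronson, *Dual mixing and quasi-mixing of inner function restrictions*, arXiv:2609.00217.

[AD] J. Aaronson, M. Denker, *Local limit theorems for partial sums of stationary sequences generated by Gibbs–Markov maps*, Stoch. Dyn. 1 (2001).

[BE] N. G. de Bruijn, P. Erdős, *Some linear and some quadratic recursion formulas I, II*, Indag. Math. 13 (1951), 14 (1952).

[BGT] N. H. Bingham, C. M. Goldie, J. L. Teugels, *Regular Variation*, Cambridge University Press, 1987.

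[BT] H. Bruin, D. Terhesiu, *Regular variation and rates of mixing for infinite measure preserving almost Anosov diffeomorphisms*, arXiv:1707.09221.

[CD] F. Caravenna, R. Doney, *Local large deviations and the strong renewal theorem*, Electron. J. Probab. 24 (2019); arXiv:1612.07635.

[D] R. A. Doney, *One-sided local large deviation and renewal theorems in the case of infinite mean*, Probab. Theory Related Fields 107 (1997).

[EFP] P. Erdős, W. Feller, H. Pollard, *A property of power series with positive coefficients*, Bull. Amer. Math. Soc. 55 (1949).

[G] S. Gouëzel, *Correlation asymptotics from large deviations in dynamical systems with infinite measure*, Colloq. Math. 125 (2011).

[GL] A. Garsia, J. Lamperti, *A discrete renewal theorem with infinite mean*, Comment. Math. Helv. 37 (1962/63).

[GOR] A. Garsia, S. Orey, E. Rodemich, *Asymptotic behavior of successive coefficients of some power series*, Illinois J. Math. 6 (1962).

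[K] K. Krickeberg, *Strong mixing properties of Markov chains with infinite invariant measure*, Proc. Fifth Berkeley Symposium, 1967.

[KT] P. Kevei, D. Terhesiu, *Strong renewal theorem and local limit theorem in the absence of regular variation*, arXiv:2005.11121.

[LT] C. Liverani, D. Terhesiu, *Mixing for some non-uniformly hyperbolic systems*, Ann. Henri Poincaré 17 (2016); arXiv:1308.2422.

[M] I. Melbourne, *Mixing for invertible infinite measure systems*, arXiv:1404.4951.

[MT] I. Melbourne, D. Terhesiu, *Operator renewal theory and mixing rates for dynamical systems with infinite measure*, Invent. Math. 189 (2012); arXiv:1008.4113.

[N] S. V. Nagaev, *The renewal theorem in the absence of power moments*, Theory Probab. Appl. 56 (2012).

[O] S. Orey, *Strong ratio limit property*, Bull. Amer. Math. Soc. 67 (1961).

[S] O. Sarig, *Existence of Gibbs measures for countable Markov shifts*, Proc. Amer. Math. Soc. 131 (2003).

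[T] M. Thaler, *The asymptotics of the Perron–Frobenius operator of a class of interval maps preserving infinite measures*, Studia Math. 143 (2000).
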